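\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\title{\bf Absolute continuity and strong solvability\\ for SDE of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\En{\mathcal{E}}
\def\G{\mathcal{G}}
\def\d{\textup{d}}
\def\ch{{\bf 1}}
\def\Id{\textup{Id}}
\def\Proof.{\noindent{\bf Proof. }}
\def\fin{\hfill$\square$\medskip}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

\begin{abstract}
A weak solution of a non-degenerate It\^o SDE has finite energy if the drift and a Haj{\l}asz gradient of the diffusion coefficient are square integrable along almost every trajectory. We prove that such solutions are strong and pathwise unique. Their flow is almost everywhere injective and sends the Gaussian measure to an absolutely continuous measure, whose entropy we bound explicitly. No condition on the divergence and no smallness condition is needed. In particular, a unique maximal flow with these properties exists whenever the drift and the gradient of the diffusion coefficient are locally square integrable in space and time. An example shows that square integrability along trajectories cannot be weakened.
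\end{abstract}

\section{Introduction}

Fix $T>0$ and Borel maps $\sigma:[0,T]\times\R^d\to\R^{d\times m}$ and $b:[0,T]\times\R^d\to\R^d$, and put $a=\sigma\sigma^*$. This paper concerns the It\^o equation
\begin{equation}\label{SDE}
\d X_t=\sigma_t(X_t)\,\d w_t+b_t(X_t)\,\d t,\qquad 0\le t\le T,
\end{equation}
driven by an $m$-dimensional Brownian motion $w$. (Other initial times reduce to $0$ by a shift.) We ask when \eqref{SDE} defines a flow $x\mapsto X_t(x)$, and when the image $(X_t)_\#\gamma_d$ of the standard Gaussian measure has a density.

Without ellipticity, the DiPerna--Lions theory \cite{DL,CD} and its stochastic versions, such as \cite{FLT}, use a weak derivative of $b$ and a bound on its divergence. With ellipticity, a bounded measurable drift already gives strong solutions \cite{Ver}. Luo \cite[Theorem 1.1]{Luo} proved that $(X_t)_\#\gamma_d$ has a density of class $L\log L$ if $\sigma$ is continuous and Sobolev, $a\ge c_1\Id$, both coefficients grow at most linearly, and
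\begin{equation}\label{old}
\int_0^T\!\!\int_{\R^d}\exp\big[c\big(|\nabla\sigma_t|^2+|\delta(\sigma_t)|^2+|\delta(b_t)|\big)\big]\d\gamma_d\,\d t<\infty
\end{equation}
for some $c>0$, where $\delta$ is the Gaussian divergence. For additive noise he later removed the condition on the divergence in the Krylov--R\"ockner class \cite{KR,Luo15}.

Strong solvability has since been extended to coefficients that are critical for the parabolic scaling \cite{BFGM,RZ,Kry,KM,BK}. The closest recent result is that of Luo and Zhao \cite{LZ}. If $a$ is bounded and uniformly elliptic, and $b$ and $\nabla\sigma$ have sufficiently small form bounds, they construct a flow of homeomorphisms with inverses in $W^{1,p}_{loc}$, $p>d$. This implies absolute continuity. For supercritical drifts there are results on weak well-posedness, see \cite{GP}. There are also counterexamples: uniqueness in law can fail for divergence-free drifts in $L^2$ \cite{LR}, and a unique weak solution need not be strong \cite{HR,LZ}.

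We show that a single condition along trajectories is enough. Let $B(R)$ be the closed ball of radius $R$ centred at $0$, and $\|\cdot\|$ the Hilbert--Schmidt norm. We assume:
\begin{enumerate}
\item[(H1)] for every $R$ there is $\Lambda_R\ge1$ with $\Lambda_R^{-1}\Id\le a\le\Lambda_R\Id$ on $[0,T]\times B(R)$;
\item[(H2)] $g:[0,T]\times\R^d\to[0,\infty]$ is a Borel function such that
$$\|\sigma_t(x)-\sigma_t(y)\|\le|x-y|\big(g_t(x)+g_t(y)\big)\quad\mbox{for }0<|x-y|\le1.$$
\end{enumerate}
For additive noise we take $g=0$. When $\sigma_t\in W^{1,1}_{loc}$, we take for $g_t$ a constant multiple of the local maximal function of $|\nabla\sigma_t|$, set equal to $\infty$ off the Lebesgue points of $\sigma_t$, see \cite{Haj}. The \emph{energy} of a continuous path $\omega$ is
$$\En_{s,t}(\omega)=\int_s^t\big(|b_u|^2+g_u^2\big)(\omega_u)\,\d u.$$
A weak solution $X$ has \emph{finite energy} if $\En_{0,T}(X)<\infty$ almost surely.

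By (H2), $\sigma_t$ has an approximate gradient a.e.\ on $\{g_t<\infty\}$, and $|\nabla\sigma_t|\le Cg_t$ there. With $\sigma^j$ denoting the columns of $\sigma$, we put
$$\tilde b=b-\frac12\sum_{j=1}^m(\sigma^j\cdot\nabla)\sigma^j,\qquad \dv\sigma=(\dv\sigma^j)_{1\le j\le m}.$$

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}.
\begin{enumerate}
\item[\rm(a)] For every probability measure $\mu$ on $\R^d$ there is a Borel map $F$ such that each weak solution of finite energy with initial law $\mu$ satisfies $X=F(X_0,w)$. Such solutions are strong, and pathwise uniqueness holds among them.
\item[\rm(b)] Suppose that such a solution $X$ exists for $\mu=\gamma_d$, and write $X_t(x)=F(x,w)_t$. Then for every $t$, almost surely, the map $x\mapsto X_t(x)$ is injective outside a Lebesgue null set, and $(X_t)_\#\gamma_d=K_t\gamma_d$ for some density $K_t$.
\item[\rm(c)] In the situation of {\rm(b)},
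\begin{equation}\label{ent}
\E\int_{\R^d}K_t\log K_t\,\d\gamma_d\le\E|X_t|^2-d+\E\int_0^t\Big(2|a_u^{-1/2}\tilde b_u|^2+\frac12|\dv\sigma_u|^2\Big)(X_u)\,\d u.
\end{equation}
\end{enumerate}
\end{theorem}

Part (a) allows $\mu$ to be a Dirac mass. For $\sigma=\Id$ it says that, in any dimension and for any Borel drift, a weak solution with $\int_0^T|b_t(X_t)|^2\d t<\infty$ is strong. Uniqueness in law in this class is a classical consequence of Girsanov's theorem, but to our knowledge strong solvability is new. It is false for path-dependent drifts, even bounded ones \cite{Ts75}; see \cite{Ust} for an entropy criterion in that setting. By \cite{LR}, some restriction on the class of solutions is necessary.

If explosion is allowed, existence need not be assumed. The next result is a stochastic counterpart of the maximal flows of \cite{ACF}, with no derivative or divergence of the drift.

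\begin{theorem}\label{maximal}
Assume {\rm(H1)}, $\sigma_t\in W^{1,1}_{loc}$, and $|b|+|\nabla\sigma|\in L^2([0,T]\times B(R))$ for every $R$. Then for a.e.\ $x$ there is a pathwise unique strong solution $X(x)$ starting from $x$, with a lifetime $\tau(x)\in(0,T]\cup\{\infty\}$, such that $|X_t(x)|+\En_{0,t}(X(x))$ is finite for $t<\tau(x)$ and is unbounded as $t\uparrow\tau(x)$ if $\tau(x)\le T$. For every $t$, almost surely, $X_t$ is injective on $\{\tau>t\}$ outside a null set, and $(X_t)_\#(\ch_{\{\tau>t\}}\gamma_d)\ll\gamma_d$.
\end{theorem}

Here are three cases without explosion.

\begin{corollary}\label{cor}
Let $\sigma_t\in W^{1,1}_{loc}$ and $0\le\alpha\in L^1(0,T)$. Assume one of the following conditions.
\begin{enumerate}
\item[\rm(i)] $a\ge c_1\Id$ with $c_1>0$, $\|\sigma_t(x)\|+|b_t(x)|\le C(1+|x|)$, and for some $k$,
$$\int_0^T\!\!\int_{\R^d}|\nabla\sigma_t|^{2(d+1)}(1+|x|)^{-k}\,\d x\,\d t<\infty.$$
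\item[\rm(ii)] $\Lambda^{-1}\Id\le a\le\Lambda\Id$, $|b|+|\nabla\sigma|\in(L^2+L^\infty)([0,T]\times\R^d)$, and $\dv(b-\frac12\dv a)\ge-\alpha(t)$ in the sense of distributions.
\item[\rm(iii)] $\sigma=\Id$, and for some $\vartheta<1$, a.e.\ $t$ and all $\varphi\in W^{1,2}(\R^d)$,
$$\|b_t\varphi\|_{L^2}^2\le\vartheta\|\nabla\varphi\|_{L^2}^2+\alpha(t)\|\varphi\|_{L^2}^2.$$
\end{enumerate}
Then a solution of finite energy with initial law $\gamma_d$ exists, so that Theorem \ref{main} applies, and $\sup_{t\le T}\E\int K_t|\log K_t|\,\d\gamma_d<\infty$.
\end{corollary}

Case (i) contains \cite[Theorem 1.1]{Luo}. Indeed, $y^{d+1}\le C|x|^{2(d+1)}+Ce^{cy-|x|^2/2}$ for $y\ge0$, so the first term in \eqref{old} alone implies the integral condition. Case (ii) is supercritical: for additive noise it covers every divergence-free $b\in L^2([0,T]\times\R^d)$. Case (iii) replaces ``sufficiently small form bound'' by an explicit threshold, for a.e.\ initial point. The constant $1$ cannot be increased, see Remark \ref{rem}.

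The last result shows how sharp the energy condition is.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item[\rm(a)] Let $\lambda:[0,T)\to[0,\infty)$ be nondecreasing, with $\int_0^T\lambda\,\d t<\infty=\int_0^T\lambda^2\,\d t$. There is a drift, smooth in $x$, with $|b_t(x)|\le\lambda(t)$, such that for $\sigma=\Id$ the measure $(X_T)_\#\gamma_d$ is almost surely singular.
\item[\rm(b)] Assume {\rm(H2)} and $\Lambda^{-1}\Id\le a\le\Lambda\Id$. There is $\kappa=\kappa(d,m,\Lambda)>0$ such that Theorem \ref{main}{\rm(a)} holds in the larger class of solutions with
$$\limsup_{s\downarrow0}\frac{\En_{s,T}(X)}{\log(1/s)}<\kappa\quad\mbox{almost surely}.$$
\end{enumerate}
\end{theorem}

Part (b) is false for large $\kappa$ when $d\ge2$, because the equation without strong solution in \cite{LZ} has $\sigma=\Id$ and $|b_t|\le Ct^{-1/2}$.

Our proofs do not approximate the coefficients. We drive two solutions $X,Y$ by Brownian motions at distance of order $\eta$, in the spirit of Tsirelson \cite{Ts97}, and estimate $\log(\eta^2+|X_t-Y_t|^2)$. This functional, and the use of maximal functions to bound it, come from Crippa and De Lellis \cite{CD}; see \cite{CJ} for SDE. The new point is that $b(x)-b(y)$ is a divergence in the direction of the diagonal, where the noise acts at full strength. An integration by parts brings in a degenerate Fisher information of $(X_t,Y_t)$, whose time integral is only $O(\log\frac1\eta)$. Fisher information was linked to the growth of tangent vectors in \cite{BBP}, building on Baxendale's entropy formula \cite{Bax}. That link is also used in the counterexample of \cite{LZ}.

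Section 2 contains an entropy identity and the a priori estimate of the density. The two-point estimate is proved in Section 3. Theorems \ref{main}, \ref{maximal} and \ref{sharp}(b) are proved in Section 4, and Corollary \ref{cor} and Theorem \ref{sharp}(a) in Section 5.

\section{Entropy estimates}

For a random vector $U$ in $\R^n$ with finite second moment, let $H(U)=H(\rho)=\int\rho\log\rho\,\d x$ if $U$ has a density $\rho$, and $H(U)=\infty$ otherwise. On laws with bounded second moments, $H$ is bounded below and weakly lower semicontinuous. It decreases under convolution. The Fisher information is $I(\rho)=\int|\nabla\rho|^2/\rho\,\d x=4\|\nabla\sqrt\rho\|_{L^2}^2$ if $\sqrt\rho\in W^{1,2}$, and $\infty$ otherwise. Relative entropy is denoted by $\Ent(\cdot\,|\,\cdot)$.

A Borel function $G:\R^n\to[0,\infty]$ is a \emph{Haj{\l}asz gradient} of $f$ if $|f(x)-f(y)|\le|x-y|(G(x)+G(y))$ for all $x\ne y$. Then $f$ is $2N$-Lipschitz on $\{G\le N\}$. Hence the approximate gradient of a scalar $f$ exists a.e.\ on $\{G<\infty\}$ and satisfies $|\nabla f|\le2G$.

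\begin{lemma}\label{product}
Let $0\le\rho\in W^{1,1}(\R^n)$, and let $f$ be bounded, with a Haj{\l}asz gradient $G\in L^1(\rho\,\d x)$. Then $f\rho\in W^{1,1}$ and $\nabla(f\rho)=f\nabla\rho+\rho\nabla f$.
\end{lemma}

\Proof. Extend $f|_{\{G\le N\}}$ to a $2N$-Lipschitz function $f_N$ with $|f_N|\le\sup|f|$. Almost everywhere, $\nabla f_N=\nabla f$ on $\{G\le N\}$ and $|\nabla f_N|\le2G$ on the complement. Also $\rho$ and $\nabla\rho$ vanish a.e.\ on $\{G=\infty\}$. The formula for $f_N$ therefore passes to the limit by dominated convergence. \fin

For constant or Lipschitz diffusion coefficients, results like the next one are known, see \cite{Fol,BRS}.

\begin{lemma}\label{identity}
Let $\d U_t=\beta_t\,\d t+S_t(U_t)\,\d w_t$, $s\le t\le T$, be an It\^o process in $\R^n$. Suppose that $S$ is bounded and Borel, $A=SS^*$ is uniformly positive definite, and $G_t$ is a jointly Borel Haj{\l}asz gradient of $S_t$. Assume
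$$H(U_s)<\infty,\qquad\E|U_s|^2+\E\int_s^T\big(|\beta_t|^2+G_t(U_t)^2\big)\d t<\infty.$$
Then each $U_t$ has a density $\rho_t$ of finite entropy, $\int_s^TI(\rho_t)\,\d t<\infty$, and
\begin{equation}\label{Hid}
H(U_T)-H(U_s)=\E\int_s^T\Big[\Big(\beta-\frac12\sum_j(S^j\cdot\nabla)S^j\Big)\cdot\xi-\frac12\dv S\cdot S^*\xi-\frac12|S^*\xi|^2\Big]\d t.
\end{equation}
Here $\xi=\nabla\rho_t/\rho_t$ is the score of $U_t$, and all functions are evaluated at $(t,U_t)$.
\end{lemma}

\Proof. Let $\mu_t$ be the law of $U_t$ and $\bar\beta_t(y)=\E(\beta_t\,|\,U_t=y)$. Take a mollifier $\phi$ which is the square of a smooth function supported in the unit ball. Put $\phi_\ee=\ee^{-n}\phi(\cdot/\ee)$, so that $\ee^2I(\phi_\ee)=I(\phi)<\infty$. By It\^o's formula, $\rho^\ee_t=\phi_\ee*\mu_t$ satisfies $\partial_t\rho^\ee=-\dv J^\ee$, where
$$J^\ee_t(x)=\int\Big(\phi_\ee(x-y)\bar\beta_t(y)-\frac12A_t(y)\nabla\phi_\ee(x-y)\Big)\mu_t(\d y).$$
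By the Cauchy--Schwarz inequality, $|J^\ee|^2/\rho^\ee$ and $|\nabla\rho^\ee|^2/\rho^\ee$ are integrable in $(t,x)$. We multiply the equation by $\log(\rho^\ee+c)$, integrate, and let $c\downarrow0$. This gives
\begin{equation}\label{Heps}
H(\rho^\ee_t)-H(\rho^\ee_s)=\int_s^t\!\!\int\frac{J^\ee_u\cdot\nabla\rho^\ee_u}{\rho^\ee_u}\,\d x\,\d u.
\end{equation}

Fix the time variable and set $\nu_x(\d y)=|\nabla\phi_\ee(x-y)|\mu(\d y)$. Let $A^\ee(x)$ be the average of $A$ with respect to $\nu_x$, or $\Id$ if $\nu_x=0$. The support of $\nu_x$ has diameter at most $2\ee$, and $CG$ is a Haj{\l}asz gradient of $A$. Thus
$$\int\|A(y)-A^\ee(x)\|\,\nu_x(\d y)\le\frac1{\nu_x(\R^n)}\iint\|A(y)-A(y')\|\,\nu_x(\d y)\nu_x(\d y')\le C\ee\int G\,\d\nu_x.$$
So $J^\ee=-\frac12A^\ee\nabla\rho^\ee+R^\ee$ with $|R^\ee(x)|\le\phi_\ee*(|\bar\beta|\mu)(x)+C\ee\int G\,\d\nu_x$. By Cauchy--Schwarz again,
$$\int\frac{|R^\ee|^2}{\rho^\ee}\,\d x\le C\int\big(|\bar\beta|^2+I(\phi)G^2\big)\d\mu.$$
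Now \eqref{Heps} and Young's inequality give $H(\rho^\ee_t)+c\int_s^tI(\rho^\ee_u)\,\d u\le H(U_s)+C$, with $c>0$ and $C$ independent of $\ee$. By lower semicontinuity, $H(U_t)<\infty$ and $\int_s^TI(\rho_t)\,\d t<\infty$. Moreover $H(\rho^\ee_t)\to H(\rho_t)$.

Lemma \ref{product} now shows that $J^\ee=\phi_\ee*(v\rho)$, where $v=\bar\beta-\frac12\dv A-\frac12A\xi\in L^2(\rho\,\d x\,\d t)$. For every $f\in L^2(\rho_t\,\d x)$ we have
$$\phi_\ee*(f\rho_t)/\sqrt{\rho^\ee_t}\to f\sqrt{\rho_t}\quad\mbox{in }L^2(\d x).$$
Indeed, the convergence holds a.e.\ on $\{\rho_t>0\}$, and the square of the left side is at most $\phi_\ee*(|f|^2\rho_t)$, which tends to $|f|^2\rho_t$ a.e.\ and in $L^1$. Taking $f=v$ and $f=\xi$, we deduce from \eqref{Heps} that $H(U_T)-H(U_s)=\int_s^T\!\int v\cdot\xi\,\rho\,\d x\,\d t$. Since $\dv A=\sum_j(S^j\cdot\nabla)S^j+S\dv S$, this is \eqref{Hid}. \fin

We localize by conditioning. This adds a drift only in the directions of the noise, which the last term of \eqref{Hid} can absorb. The following fact is standard, see \cite{Leo}.

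\begin{lemma}\label{cond}
Let $w$ be a Brownian motion on a filtered probability space, let $p=\P(\Gamma)>0$, and put $\Q=\P(\cdot\,|\,\Gamma)$. There is a progressive process $h$ such that $\hat w=w-\int_0^\cdot h_t\,\d t$ is a $\Q$-Brownian motion and $\E_\Q\int_0^T|h_t|^2\d t\le2\log(1/p)$.
\end{lemma}

\Proof. For bounded progressive $k$, Jensen's inequality applied to the exponential martingale gives $\E_\Q\int k\cdot\d w\le\log(1/p)+\frac12\E_\Q\int|k|^2\d t$. Rescaling $k$ and using the Riesz theorem, we find $h$ with the stated bound and $\E_\Q\int k\cdot\d w=\E_\Q\int k\cdot h\,\d t$. So $\hat w$ is a $\Q$-martingale, and L\'evy's theorem applies. \fin

For $R\ge1$ and $0\le\kappa\le1$, let $\G(R,\kappa)$ be the set of continuous paths $\omega:[0,T]\to B(R)$ such that
$$\En_{s,T}(\omega)\le R+\kappa\log^+(1/s)\quad\mbox{for all }s\in(0,T].$$
We say that a continuous adapted process \emph{solves \eqref{SDE} on $\Gamma$} if it satisfies the equation up to a stopping time which is at least $T$ on $\Gamma$.

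Under the conditioned measures below, all solutions stay in $B(R)$. We may therefore replace $\sigma$ by $(\Id,0)$ outside $B(R)$. With $\Lambda=\Lambda_R$, we then have $\Lambda^{-1}\Id\le a\le\Lambda\Id$ everywhere, and a Haj{\l}asz gradient of $\sigma_t$ is
$$\bar g_t=g_t+\sqrt{d\Lambda}\ \mbox{ on }B(R),\qquad\bar g_t=\infty\ \mbox{ elsewhere}.$$
The law of a random variable $Z$ under $\Q$ is denoted by $\Q_Z$.

\begin{theorem}\label{apriori}
Let $X_0$ have law $\gamma_d$, and let $X$ solve \eqref{SDE} on an event $\Gamma\subset\{X\in\G(R,0)\}$ of probability $p>0$. Take $\Q$ and $h$ from Lemma \ref{cond}, and put $u_t=(\sigma_t^*a_t^{-1}\tilde b_t)(X_t)$ and $\theta_t=\dv\sigma_t(X_t)$. Then
$$\Ent\big(\Q_{(X_T,w)}\,|\,\gamma_d\otimes\Q_w\big)\le2\log\frac1p+\E_\Q\Big[|X_T|^2-|X_0|^2+\frac12\int_0^T\big(|2u+h|^2+|h-\theta|^2\big)\d t\Big]<\infty.$$
\end{theorem}

\Proof. We work under $\Q$. Fix times $t_1,\dots,t_l$ and $\eta>0$. Enlarge the space by an independent $lm$-dimensional Brownian motion $w'$ with standard Gaussian initial value, and put
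$$V_t=(w_{t\wedge t_1},\dots,w_{t\wedge t_l})+\eta w'_t.$$
Then $\d V=e_t\,\d w+\eta\,\d w'$ with a bounded deterministic matrix $e_t$. The process $U=(X,V)$ has the non-degenerate diffusion coefficient $S=\bigl(\begin{smallmatrix}\sigma&0\\ e&\eta\Id\end{smallmatrix}\bigr)$. Hence Lemma \ref{identity} applies on $[0,T]$ to $U$, $X$ and $V$. Denote their scores by $\xi$, $\xi^X$ and $\xi^V$, and set
$$\zeta=S^*\xi,\qquad\zeta^X=(\sigma^*\xi^X,0),\qquad\zeta^V=(e^*\xi^V,\eta\xi^V).$$
Extend $u,h,\theta$ by zeros to vectors of the same length. Let $\rho$ be the density of $U_t$. Integrating $\nabla\rho$ in the second variable, and $\dv(S^j\rho)$ in the first (by Lemma \ref{product}), we obtain
$$\E_\Q(\zeta\,|\,X_t)=\zeta^X,\qquad\E_\Q(\zeta+\theta\,|\,V_t)=\zeta^V.$$
Since $\tilde b=\sigma u$, formula \eqref{Hid} gives, for a.e.\ $t$,
\begin{align*}
H(U_t)'&=\E_\Q\big[u\cdot\zeta^X+(h-\tfrac12\theta)\cdot\zeta-\tfrac12|\zeta|^2\big],\\
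H(X_t)'&=\E_\Q\big[(u+h-\tfrac12\theta)\cdot\zeta^X-\tfrac12|\zeta^X|^2\big],\\
H(V_t)'&=\E_\Q\big[h\cdot\zeta^V-\tfrac12|\zeta^V|^2\big].
\end{align*}
The vector $\chi=\zeta+\theta-\zeta^V$ is orthogonal to $\zeta^V$ in $L^2(\Q)$, and $\E_\Q(\theta\cdot\zeta)=\E_\Q(\theta\cdot\zeta^X)$. Therefore
\begin{align*}
\big(H(U_t)-H(V_t)+H(X_t)\big)'
&=\E_\Q\big[(2u+h)\cdot\zeta^X-\tfrac12|\zeta^X|^2+h\cdot\chi-\tfrac12|\chi|^2-h\cdot\theta+\tfrac12|\theta|^2\big]\\
&\le\tfrac12\E_\Q\big[|2u+h|^2+|h-\theta|^2\big].
\end{align*}
On the other hand,
$$H(U_t)-H(V_t)+H(X_t)+\E_\Q|X_t|^2+d\log2\pi=\Ent(\Q_{U_t}|\,\gamma_d\otimes\Q_{V_t})+\Ent(\Q_{X_t}|\,\gamma_d).$$
At $t=0$ this is at most $2\log(1/p)$, because $V_0$ is independent of $X_0$ and $\Q_{X_0}\le\gamma_d/p$. The asserted bound thus holds for $\Ent(\Q_{(X_T,V_T)}|\,\gamma_d\otimes\Q_{V_T})$. Let $\eta\to0$, using the joint lower semicontinuity of $\Ent$. Finally let $\{t_1,\dots,t_l\}$ increase to a dense set, using the continuity of $\Ent$ along increasing $\sigma$-fields. \fin

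\section{Two-point estimate}

We recall Krylov's estimate, see \cite[Section 3]{GM}.

\begin{lemma}\label{krylov}
Let $\d U_t=\beta_t\,\d t+S_t\,\d w_t$ be an It\^o process in $\R^n$. For every Borel $f\ge0$,
$$\E\int_0^T(\det S_tS_t^*)^{\frac1{n+1}}f(t,U_t)\,\d t\le C_{n,T}\Big[\E\int_0^T\|S_t\|^2\d t+\Big(\E\int_0^T|\beta_t|\,\d t\Big)^2\Big]^{\frac n{2n+2}}\|f\|_{L^{n+1}}.$$
\end{lemma}

In this section $0<\eta<1$ and $r=\sqrt{1-\eta^2}$. We write
$$|z|_\eta=\sqrt{\eta^2+|z|^2},\qquad\ell(z)=\log|z|_\eta,\qquad S(x,y)=\begin{pmatrix}\sigma(x)&0\\ r\sigma(y)&\eta\sigma(y)\end{pmatrix},$$
and $G(x,y)=\bar g(x)+\bar g(y)$. Constants $C$ depend only on $d,m,\Lambda$. The function $G\ge1$ is a Haj{\l}asz gradient of $S$, and $SS^*\ge\eta^2(2\Lambda)^{-1}\Id$. Moreover,
\begin{equation}\label{elem}
|\nabla\ell(z)|\le|z|_\eta^{-1},\qquad|\nabla^2\ell(z)|\le C|z|_\eta^{-2},\qquad\|\sigma(x)-r\sigma(y)\|+\eta\|\sigma(y)\|\le CG|x-y|_\eta.
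\end{equation}

The next inequality, in which time is fixed, is the main step. It involves no derivative of $b$, and its constant does not depend on $\eta$.

\begin{lemma}\label{key}
Let $\rho$ be a probability density on $\R^{2d}$ with $I(\rho)<\infty$, marginals $\rho_1,\rho_2$ and score $\xi=(\xi_1,\xi_2)$. Denote the norm of $L^2(\rho\,\d x\,\d y)$ by $\|\cdot\|_\rho$, and put $\bar b(x,y)=|b(x)|+|b(y)|$. If $\|\bar b\|_\rho$ and $\|G\|_\rho$ are finite, then
$$\Big|\iint\nabla\ell(x-y)\cdot\big(b(x)-b(y)\big)\rho\,\d x\,\d y\Big|\le C\|\bar b\|_\rho\Big(\|S^*\xi\|_\rho+\|G\|_\rho+\sqrt{I(\rho_1)+I(\rho_2)}\Big).$$
\end{lemma}

\Proof. Since $\nabla\ell$ is bounded, both sides are continuous in $b\in L^2((\rho_1+\rho_2)\d x)$. So we may assume $b\in C_c^\infty$. For $\ee>0$ put
$$\psi=\ee+\sqrt{\rho_1}+\sqrt{\rho_2},\qquad\Psi(x,y)=\psi(x)+\psi(y),\qquad f=\psi b.$$
Then
\begin{equation}\label{alg}
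\big(b(x)-b(y)\big)\Psi=2\big(f(x)-f(y)\big)-\big(b(x)+b(y)\big)\big(\psi(x)-\psi(y)\big).
\end{equation}
Let $\Theta^j$ be the $j$-th partial derivative of the Newtonian potential of $f$. Then $\Theta\in W^{1,2}_{loc}$, $\sum_j\partial_j\Theta^j=f$ and $\|\nabla\Theta\|_{L^2}=\|f\|_{L^2}$. With $M$ the Hardy--Littlewood maximal operator, define
$$v_1=\frac{M|\nabla\Theta|(x)+M|\nabla\Theta|(y)}\Psi,\qquad v_2=\frac{M|\nabla\psi|(x)+M|\nabla\psi|(y)}\Psi.$$
Since $\rho_1(x)\le\Psi^2$ and $\rho_2(y)\le\Psi^2$, the maximal inequality in $L^2(\d x)$ gives
\begin{equation}\label{v12}
\|v_1\|_\rho\le C\|\psi b\|_{L^2},\qquad\|v_2\|_\rho\le C\sqrt{I(\rho_1)+I(\rho_2)}.
\end{equation}

Write $z=x-y$ and define $\Phi\in W^{1,1}_{loc}(\R^{2d};\R^d)$ by
$$\Phi^j=\Psi^{-1}\,\nabla\ell(z)\cdot\big(\Theta^j(x)-\Theta^j(y)\big).$$
Every $\varphi\in W^{1,1}_{loc}$ satisfies $|\varphi(x)-\varphi(y)|\le C|z|(M|\nabla\varphi|(x)+M|\nabla\varphi|(y))$ a.e., see \cite{Haj}. Together with \eqref{elem}, this yields a.e.
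\begin{equation}\label{Phi}
|\Phi|\le Cv_1,\qquad\frac{|\nabla\Psi|}\Psi+\frac{|\psi(x)-\psi(y)|}{|z|_\eta\Psi}\le Cv_2,\qquad|\nabla\Phi|\le Cv_1\big(|z|_\eta^{-1}+v_2\big).
\end{equation}
The operator $D=\nabla_x+\nabla_y$ annihilates functions of $z$. Hence
$$D\cdot\Phi=\Psi^{-1}\nabla\ell(z)\cdot\big(f(x)-f(y)\big)-\Psi^{-1}\Phi\cdot D\Psi.$$
Comparing with \eqref{alg}, we get
\begin{equation}\label{diag}
\big|\nabla\ell(z)\cdot(b(x)-b(y))-2D\cdot\Phi\big|\le C(v_1+\bar b)v_2.
\end{equation}

It remains to estimate $\iint(D\cdot\Phi)\rho$. The first block of $S^*\xi$ is $\zeta_1=\sigma(x)^*\xi_1+r\sigma(y)^*\xi_2$, so
$$\xi_1+\xi_2=a(x)^{-1}\sigma(x)\zeta_1+\Xi\,\xi_2,\qquad\Xi=a(x)^{-1}\sigma(x)\big(\sigma(x)-r\sigma(y)\big)^*.$$
The matrix $\Xi$ has Haj{\l}asz gradient $CG$ and satisfies $\|\Xi\|\le C\min(1,G|z|_\eta)$. By Lemma \ref{product}, $\Xi\rho\in W^{1,1}$. We integrate by parts along $D$, and then integrate the term containing $\Xi$ back in $y$:
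\begin{align*}
\iint(D\cdot\Phi)\rho&=-\iint\Phi\cdot(\xi_1+\xi_2)\rho\\
&=-\iint\Phi\cdot a(x)^{-1}\sigma(x)\zeta_1\,\rho+\sum_{j,k}\iint\big(\Xi^{jk}\partial_{y_k}\Phi^j+\Phi^j\partial_{y_k}\Xi^{jk}\big)\rho.
\end{align*}
Both steps are justified. For $\varphi=\rho$ or $\varphi=\Xi^{jk}\rho$, the functions $\Phi\varphi$, $\Phi\nabla\varphi$ and $\varphi\nabla\Phi$ are integrable by \eqref{Phi}, so that $\Phi\varphi\in W^{1,1}(\R^{2d})$.

By \eqref{Phi}, the last integrand is at most $Cv_1(G+v_2)\rho$ in absolute value. In view of \eqref{diag}, the integral in the statement is therefore bounded by
$$C\|v_1\|_\rho\big(\|S^*\xi\|_\rho+\|G\|_\rho+\|v_2\|_\rho\big)+C\|\bar b\|_\rho\|v_2\|_\rho.$$
Insert \eqref{v12} and let $\ee\to0$, noting that $\lim_{\ee\to0}\|\psi b\|_{L^2}\le2\|\bar b\|_\rho$. \fin

Let $(w,w')$ be a $2m$-dimensional Brownian motion and put $w^\eta=rw+\eta w'$.

\begin{theorem}\label{two}
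There are $C_0=C_0(d,m,\Lambda_R)$ and $\eta_0=\eta_0(d,m,\Lambda_R,R,T)>0$ with the following property. Let $\eta\le\eta_0$. Let $X$ and $Y$ solve \eqref{SDE}, driven by $w$ and $w^\eta$ respectively, on an event $\Gamma\subset\{X,Y\in\G(R,\kappa)\}$ of probability $p>0$. Then
\begin{equation}\label{twoest}
\bigg|\E\bigg(\log\frac{|X_T-Y_T|_\eta}{|X_0-Y_0|_\eta}\,\bigg|\,\Gamma\bigg)\bigg|^2\le C_0\Big(R+T+\kappa\log\frac1\eta\Big)\log\frac1{\eta p}.
\end{equation}
\end{theorem}

\Proof. Put $N=R+T+\kappa\log\frac1\eta$ and $L=\log\frac1{\eta p}$. We choose $\eta_0$ so small that $2\eta^2<T$, $L\ge1$, $N\le2L$, and the volume of $B(R)$ is at most $e^L$. Apply Lemma \ref{cond} to $(w,w')$. Under $\Q=\P(\cdot\,|\,\Gamma)$, the process $U=(X,Y)$ satisfies
$$\d U=\big(b(X),b(Y)\big)\d t+S(U)(\d\hat w+h\,\d t),\qquad\E_\Q\int_0^T|h|^2\d t\le2L.$$
The definition of $\G(R,\kappa)$ gives
\begin{equation}\label{en}
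\int_{\eta^2}^T(\bar b^2+G^2)(U_t)\,\d t\le CN,\qquad\int_0^s\bar b(U_t)\,\d t\le C\sqrt{s\big(R+\kappa\log^+(1/s)\big)}\quad(s\le T).
\end{equation}
For the second bound, apply Cauchy--Schwarz on each interval $[2^{-j}s,2^{1-j}s]$ and sum.

\emph{Step 1: entropy at a small time.} Apply Lemma \ref{krylov} under $\Q$, with $n=2d$, and put $q=1+1/n$. By duality, the measure $\d t\,\Q_{U_t}$ has a density with $L^q$ norm at most $C'\eta^{-2}p^{-1}$, where $C'$ depends also on $R$ and $T$. After decreasing $\eta_0$, this is at most $e^{3L}$. Hence there is $s\in[\eta^2,2\eta^2]$ such that $U_s$ has a density with $\int\rho_s^q\le\eta^{-2}e^{3qL}\le e^{8L}$. By Jensen's inequality,
$$H(X_s)+H(Y_s)\le H(U_s)\le n\log\int\rho_s^q\le CL.$$
Since $X$ and $Y$ stay in $B(R)$, the entropies of $X_t$, $Y_t$ and $U_t$ are always at least $-2L$. In particular $H(X_s)\le CL$ and $H(Y_s)\le CL$.

\emph{Step 2: Fisher information.} Apply \eqref{Hid} on $[s,T]$ to $X$ and to $Y$. Their ellipticity constants do not depend on $\eta$. So Step 1, \eqref{en} and Young's inequality give, for their scores,
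\begin{equation}\label{F1}
\E_\Q\int_s^T\big(|\xi^X|^2+|\xi^Y|^2\big)\d t\le CL.
\end{equation}
Next apply \eqref{Hid} to $U$. Since $r^2+\eta^2=1$, we have
$$\big(b(x),b(y)\big)-\frac12\sum_j(S^j\cdot\nabla)S^j=\big(\tilde b(x),\tilde b(y)\big).$$
Also $\E_\Q(\xi_1|X_t)=\xi^X$ and $\E_\Q(\xi_2|Y_t)=\xi^Y$. Therefore
$$H(U_T)-H(U_s)=\E_\Q\int_s^T\Big[\tilde b(X)\cdot\xi^X+\tilde b(Y)\cdot\xi^Y+\Big(h-\frac12\dv S\Big)\cdot S^*\xi-\frac12|S^*\xi|^2\Big]\d t.$$
Here $|\tilde b|\le|b|+C\bar g$ and $|\dv S|\le CG$. Using \eqref{F1}, we obtain
\begin{equation}\label{F2}
\E_\Q\int_s^T|S^*\xi|^2\d t\le CL.
\end{equation}

\emph{Step 3: the distance.} Let $Z=X-Y$. By It\^o's formula and \eqref{elem},
$$\big|\E_\Q[\ell(Z_T)-\ell(Z_s)]\big|\le\int_s^T\big|\E_\Q\big[\nabla\ell(Z_t)\cdot(b_t(X_t)-b_t(Y_t))\big]\big|\,\d t+C\,\E_\Q\int_s^T(G^2+G|h|)\,\d t.$$
Lemma \ref{key} and \eqref{en}--\eqref{F2} bound the right side by $C\sqrt{NL}$. On $[0,s]$ we use $|\nabla\ell|\le1/\eta$ and \eqref{en}:
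$$\E_\Q|\ell(Z_s)-\ell(Z_0)|\le\eta^{-1}\E_\Q|Z_s-Z_0|\le C\eta^{-1}\sqrt s\,\big(\sqrt N+\sqrt L\big)\le C\sqrt{NL}.$$
Adding the two bounds proves \eqref{twoest}. \fin

\section{Proofs of Theorems \ref{main} and \ref{maximal}}

The results of Sections 2 and 3 hold with any $t\in(0,T]$ in place of $T$. We shall also use the following consequence of Lusin's theorem. If $X_0$ is independent of $(w,w')$, then $(X_0,w^\eta)$ has the same law as $(X_0,w)$ and converges to it. Hence
\begin{equation}\label{lusin}
\lim_{\eta\to0}\E|f(X_0,w^\eta)-f(X_0,w)|=0\quad\mbox{for every bounded Borel }f.
\end{equation}

\noindent{\bf Proof of Theorems \ref{main}(a) and \ref{sharp}(b).} Take $\kappa=0$ for the first statement, and $\kappa=\min(1,1/(2C_0))$ for the second. In both cases the solutions considered belong almost surely to $\bigcup_R\G(R,\kappa)$.

Take two such solutions with initial law $\mu$, possibly equal. Let $\pi^i(x,w;\cdot)$, $i=1,2$, be their conditional laws given the initial point and the driving path. Let $X_0$ have law $\mu$ and be independent of $(w,w')$. Given these variables, draw $X$ and $Y$ independently from $\pi^1(X_0,w;\cdot)$ and $\pi^2(X_0,w^\eta;\cdot)$. The kernels $\pi^i$ are non-anticipating, as in the proof of the Yamada--Watanabe theorem \cite[Chapter IV, Theorem 1.1]{IW}. Hence $(w,w')$ is a Brownian motion in the joint filtration, and $X,Y$ solve \eqref{SDE}, driven by $w,w^\eta$, with $X_0=Y_0$.

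Fix $R$, a time $t>0$ and two closed balls $D_1,D_2$ at distance $c>0$. Put
$$A_i=\{\omega\in\G(R,\kappa):\omega_t\in D_i\},\qquad\Gamma_\eta=\{X\in A_1,\ Y\in A_2\}.$$
By \eqref{lusin}, $\P(\Gamma_\eta)$ converges to $p_0=\E[\pi^1(X_0,w;A_1)\,\pi^2(X_0,w;A_2)]$. If $p_0>0$, then \eqref{twoest} gives, for small $\eta$,
$$\log^2\frac c\eta\le C_0\Big(R+T+\kappa\log\frac1\eta\Big)\log\frac2{\eta p_0}.$$
Letting $\eta\to0$ yields $1\le C_0\kappa$, which is false. Thus $p_0=0$.

Let $R$, $t$ and the balls range over countable dense families. We find that, almost surely, $\pi^1(X_0,w;\cdot)\otimes\pi^2(X_0,w;\cdot)$ is carried by the diagonal. Both kernels are then the same Dirac mass, at a point $F(X_0,w)$. Keeping the first solution fixed shows that one $F$ serves for all solutions. Since $\pi^1$ is non-anticipating, $F(X_0,w)$ is adapted to the completed filtration of $(X_0,w)$. \fin

\noindent{\bf Proof of Theorem \ref{main}(b) and (c).} We may take $t=T$.

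\emph{The density.} Apply Theorem \ref{apriori} with $\Gamma=\{X\in\G(R,0)\}$. As the relative entropy is finite,
$$\Q_{(X_T,w)}\ll\gamma_d\otimes\Q_w\ll\gamma_d\otimes\P_w.$$
When $R\to\infty$, we have $p\to1$ and $\Q\to\P$ in total variation. Thus $\P_{(X_T,w)}$ has a density $K_T(x,w)$ with respect to $\gamma_d\otimes\P_w$. Since $X=F(X_0,w)$ and $X_0$ is independent of $w$, this says that $(X_T)_\#\gamma_d=K_T\gamma_d$ almost surely. Moreover $\E_\Q\int|h|^2\d t\to0$ and $|u|=|a^{-1/2}\tilde b|$. So \eqref{ent} follows from Theorem \ref{apriori} and the lower semicontinuity of $\Ent$.

\emph{Injectivity.} Fix $R$ and disjoint closed balls $D_1,D_2$. Write $\G=\G(R,0)$, $\ee=\sqrt\eta$ and $Y(y)=F(y,w^\eta)$. Let $x,y$ be independent with law $\gamma_d$, and independent of $(w,w')$. Consider the events
\begin{align*}
\Gamma_1&=\{x\in D_1,\ y\in D_2,\ X(x),Y(y)\in\G,\ |X_T(x)-Y_T(y)|\le2\ee\},\\
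\Gamma_2&=\{X(y),Y(y)\in\G,\ |X_T(y)-Y_T(y)|>\ee\}.
\end{align*}
For small $\eta$, the logarithm in \eqref{twoest} is at most $-\frac13\log\frac1\eta$ on $\Gamma_1$, and at least $\frac12\log\frac1\eta$ on $\Gamma_2$. Theorem \ref{two} with $\kappa=0$ therefore gives, for some $c>0$,
\begin{equation}\label{tail}
\P(\Gamma_i)\le\eta^{-1}\exp(-c\log^2\eta)=o(\ee^d),\qquad i=1,2.
\end{equation}

Let $\nu$ be the restriction of $\gamma_d$ to the random set $\{x:X(x)\in\G\}$, and let $k_i$ be the Lebesgue density of $(X_T)_\#(\ch_{D_i}\nu)$. Define $k_2^\eta\le k_2$ in the same way, keeping only the points $y\in D_2$ for which also $Y(y)\in\G$ and $|X_T(y)-Y_T(y)|\le\ee$. By \eqref{lusin} and the bound on $\P(\Gamma_2)$, we have $k_2^\eta\to k_2$ in $L^1(\P\otimes\d z)$. The averages of $k_2^\eta$ over balls of radius $\ee$ then converge to $k_2$ in the same space. On the other hand,
$$\E\iint_{|z-z'|\le\ee}k_1(z)k_2^\eta(z')\,\d z\,\d z'\le\P(\Gamma_1)=o(\ee^d).$$
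By Fatou's lemma, $\E\int k_1k_2\,\d z=0$.

Disintegrate $\nu$ along $X_T$ into probability measures $\nu_z$. We have shown that, almost surely, $\nu_z(D_1)\nu_z(D_2)=0$ for $(X_T)_\#\nu$-a.e.\ $z$ and all disjoint rational closed balls. So these $\nu_z$ are Dirac masses, and $X_T$ is injective outside a $\nu$-null set. Let $R\to\infty$ to conclude. \fin

For existence we use the Fokker--Planck equation, following \cite{Fig}. The superposition principle \cite[Theorem 2.5]{Tre} states the following. A narrowly continuous curve of probability measures that solves this equation, with $\int_0^T\!\int(\|a\|+|b|)\,\d\mu_t\,\d t<\infty$, consists of the marginals of a solution to the martingale problem.

\begin{lemma}\label{exist}
Let $\Lambda^{-1}\Id\le a\le\Lambda\Id$, $|b|+|\nabla a|\in L^2+L^\infty$, and $\dv(b-\frac12\dv a)\ge-\alpha(t)$ with $0\le\alpha\in L^1(0,T)$. Then \eqref{SDE} has a weak solution with initial law $\gamma_d$ whose marginals have uniformly bounded densities and second moments.
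\end{lemma}

\Proof. Let $a^n,b^n$ be mollifications of $a,b$ in $x$. The densities of the corresponding diffusions started from $\gamma_d$ solve
$$\partial_t\rho^n=\tfrac12\dv(a^n\nabla\rho^n)-\dv\big((b^n-\tfrac12\dv a^n)\rho^n\big).$$
The maximum principle gives $\rho^n\le\exp\|\alpha\|_{L^1}$. Hence $\iint|b^n|^2\rho^n$, and then the second moments, are bounded uniformly in $n$. Since $a^n\to a$ and $b^n\to b$ in $L^1_{loc}$, a weak$^*$ limit of $\rho^n$ is a bounded probability solution of the Fokker--Planck equation for $(a,b)$ with initial value $\gamma_d$. Apply the superposition principle to its narrowly continuous version. \fin

\noindent{\bf Proof of Theorem \ref{maximal}.} By the maximal inequality, $g\in L^2([0,T]\times B(R))$ for every $R$. For an integer $R\ge1$, let $\tau_R$ be the first time at which $|X_t|+\En_{0,t}(X)\ge R$, with $\tau_R=\infty$ if there is no such time in $[0,T]$.

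We first construct a weak solution up to $\tau_R$. Take a cut-off function $\varphi\in C_c^\infty(\R^d,[0,1])$ equal to $1$ on $B(R+1)$, and put
$$\hat a=\varphi a+(1-\varphi)\Id,\qquad\hat b=\tfrac12\dv\hat a.$$
Let $\hat\sigma=\sigma$ on $B(R+1)$ and $\hat\sigma=(\hat a^{1/2},0)$ elsewhere. Lemma \ref{exist} gives a solution $X$ for $(\hat\sigma,\hat b)$ with initial law $\gamma_d$ and bounded densities. Its energy, computed with $b$ and $g$, is therefore almost surely finite. Since $|\hat b|\le Cg$ a.e.\ on $B(R)$, the process $\ch_{\{t<\tau_R\}}\sigma^*a^{-1}(b-\hat b)(X_t)$ has bounded norm in $L^2(0,T)$. Girsanov's theorem turns $X_{\cdot\wedge\tau_R}$ into a solution of \eqref{SDE} stopped at $\tau_R$, with initial law $\gamma_d$.

On $\{\tau_R>t\}$, such a stopped solution solves \eqref{SDE} and belongs to $\G(R,0)$, both with horizon $t$. This event is determined by the path on $[0,t]$. Repeat the proof of Theorem \ref{main}(a) with $A_i=\{\tau_R>t,\ \omega_t\in D_i\}$. It shows that two stopped solutions, conditionally independent given $(X_0,w)$, agree until one of them is stopped. At that time $|X_t|+\En_{0,t}(X)$ has reached $R$ for both, so they coincide. Hence, for any initial law, stopped solutions are strong and pathwise unique.

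In particular the stopped solutions are consistent in $R$. They define $X(x)$ for a.e.\ $x$ up to $\tau=\lim_R\tau_R$, and $\tau>0$ because $\tau_R>0$ for $R>|x|$. Any other solution with the stated properties agrees with $X(x)$ up to each $\tau_R$. Finally, the proof of Theorem \ref{main}(b), with $\{\tau_R>t\}$ in place of $\{X\in\G(R,0)\}$, gives absolute continuity and injectivity on $\{\tau_R>t\}$. These sets increase to $\{\tau>t\}$. \fin

\section{Applications and a counterexample}

\noindent{\bf Proof of Corollary \ref{cor}.} Since $K|\log K|\le K\log K+2/e$, it suffices to find a solution of finite energy for which the right side of \eqref{ent} is bounded in $t$.

(i) Let $X$ be the maximal solution of Theorem \ref{maximal}, with initial law $\gamma_d$. By linear growth, $\sup_{t<\tau}|X_t|$ has moments of all orders. The diffeomorphism $\varphi(x)=(1+|x|^2)^lx$ has Jacobian determinant $J\ge(1+|x|^2)^{ld}$, and its derivatives grow polynomially. Apply Lemma \ref{krylov} to $\varphi(X_{\cdot\wedge\tau_R})$ and the function $(J^{-2/(d+1)}f)\circ\varphi^{-1}$. Changing variables and letting $R\to\infty$, we get for every $l\geq1$
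$$\E\int_0^{T\wedge\tau}f(t,X_t)\,\d t\le C_l\Big(\int_0^T\!\!\int f^{d+1}(1+|x|^2)^{-ld}\,\d x\,\d t\Big)^{\frac1{d+1}}.$$
The choices $f=g^2\ch_{B(n)}$, $n\ge1$, show that the energy stays bounded almost surely, so $\tau=\infty$. The choice $f=(1+|x|)^2(1+|\nabla\sigma|^2)$, with $l$ large, bounds the right side of \eqref{ent}.

(ii) Take the solution of Lemma \ref{exist}. Its densities are bounded and $|b|^2+g^2\in L^1+L^\infty$, so $\E\,\En_{0,T}(X)<\infty$. This bounds the integral in \eqref{ent}.

(iii) Let $b^n=b\ch_{\{|b|\le n\}}$. Let $X^n$ be the solution with drift $b^n$ and initial law $\gamma_d$, and let $\rho^n_t$ be its densities. Put $e_n=\E\int_0^T|b^n_t(X^n_t)|^2\d t$ and $j_n=\int_0^TI(\rho^n_t)\,\d t$, which is finite by Lemma \ref{identity}. The form bound, applied to $\sqrt{\rho^n_t}$, gives $e_n\le\vartheta j_n/4+\|\alpha\|_{L^1}$. Comparison with a Gaussian law gives $H(X^n_T)\ge-C-\frac d2\log\E|X^n_T|^2$, and $\E|X_T^n|^2\le C(1+e_n)$. So \eqref{Hid} yields
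$$\tfrac12j_n\le\sqrt{e_nj_n}+C+C\log(1+e_n).$$
As $\vartheta<1$, the sequences $j_n$ and $e_n$ are bounded.

Let $Z_n$ be the Girsanov density of the law of $X^n$ with respect to that of $X_0+w$. Then $\E(Z_n\log Z_n)=e_n/2$, so the $Z_n$ are uniformly integrable. Since $b\in L^2_{loc}$, they converge in probability to the Girsanov exponential $Z$ of $b$. Thus $\E Z=1$, and $Z$ defines a weak solution. Its expected energy is finite by Fatou's lemma, which also bounds its second moments. \fin

\noindent{\bf Proof of Theorem \ref{sharp}(a).} It suffices to treat $d=1$; in higher dimension, let the drift act on the first coordinate. Choose $0=t_0<t_1<\cdots\uparrow T$ such that $\int_{I_k}\lambda^2\d t=1$ on $I_k=[t_{k-1},t_k)$. Put
$$b_t(x)=\lambda(t)\sin(n_kx),\qquad t\in I_k,$$
with integers $n_k$ to be chosen. For $t<T$, the map $X_t$ is an increasing diffeomorphism with $\log X'_t=\int_0^tb'_u(X_u)\,\d u$. Since $\lambda\in L^1$, the limit $X_T$ exists and is nondecreasing.

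On $I_k$ the function $\lambda$ is bounded and monotone. Apply It\^o's formula there to $\lambda n_k^{-2}\sin(n_kX)$, $\lambda^2n_k^{-2}\cos(2n_kX)$ and $\lambda n_k^{-1}\cos(n_kX)$. We find that the three random variables
$$\int_{I_k}b(X)\,\d t,\qquad2\int_{I_k}b(X)^2\d t-1,\qquad\int_{I_k}(b'+2b^2)(X)\,\d t+2\int_{I_k}b(X)\,\d w$$
have $L^1(\P)$ norms with sum at most $C_k/n_k$. Here $C_k$ depends neither on the initial point nor on the frequencies. If $C_j/n_j\le2^{-j}$ for all $j$, it follows that
$$\E|\log X'_{t_k}(x)+k|\le1+2\sqrt k.$$
Hence $X'_{t_k}\to0$ in $\P\otimes\gamma_1$-measure.

We choose the frequencies inductively, starting with $n_1\ge2C_1$. Given $n_1,\dots,n_k$, take $\ee_k\in(0,1/k)$ such that $\ee_k^{-1}(X_{t_k}(x+\ee_k)-X_{t_k}(x))$ is within $1/k$ of $X'_{t_k}(x)$ outside a set of $\P\otimes\gamma_1$-measure $1/k$. Then choose $n_{k+1}$ with $C_{k+1}/n_{k+1}\le2^{-k-1}\min_{j\le k}\ee_j$. For all $x$ and $k$ this gives
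$$\E|X_T(x)-X_{t_k}(x)-(w_T-w_{t_k})|\le2^{-k}\ee_k.$$
Therefore $\ee_k^{-1}(X_T(x+\ee_k)-X_T(x))\to0$ in measure. A monotone function is differentiable a.e., so almost surely $X'_T=0$ a.e. The image of the set $\{X_T'=0\}$ is Lebesgue null, and it carries $(X_T)_\#\gamma_1$. \fin

\begin{remark}\label{rem}
For $d\ge3$, the drift $-\frac{d-2}2\sqrt\vartheta\,x/|x|^2$ has form bound $\vartheta$, by Hardy's inequality. Until it reaches $0$, the process $|X|$ is a Bessel process of dimension $d-(d-2)\sqrt\vartheta$. If $\vartheta>1$, it reaches $0$ before time $T$ with positive probability, and the energy is then infinite. So Corollary \ref{cor}(iii) fails for $\vartheta>1$, and the lifetime in Theorem \ref{maximal} can be finite.
\end{remark}

\begin{remark}
The density $K_t$ may vanish on a set of positive measure: for $d=1$, $\sigma=1$ and $b(x)=-x^3$, the set $X_t(\R)$ is bounded for $t>0$. Unlike \cite{LZ}, we do not obtain continuity of the flow in $x$. We also do not know whether, for Sobolev $\sigma$, the maximal function $g$ can be replaced by $|\nabla\sigma|$ itself in the definition of the energy.
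\end{remark}

\begin{thebibliography}{99}

\bibitem{ACF} L. Ambrosio, M. Colombo and A. Figalli, {\it Existence and uniqueness of maximal regular flows for non-smooth vector fields}. Arch. Ration. Mech. Anal. 218 (2015), 1043--1081.

\bibitem{Bax} P.H. Baxendale, {\it Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms}. Probab. Theory Related Fields 81 (1989), 521--554.

\bibitem{BFGM} L. Beck, F. Flandoli, M. Gubinelli and M. Maurelli, {\it Stochastic ODEs and stochastic linear PDEs with critical drift: regularity, duality and uniqueness}. Electron. J. Probab. 24 (2019), no. 136.

\bibitem{BBP} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, {\it A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations}. Invent. Math. 227 (2022), 429--516.

\bibitem{BRS} V.I. Bogachev, M. R\"ockner and S.V. Shaposhnikov, {\it Global regularity and bounds for solutions of parabolic equations for probability measures}. Theory Probab. Appl. 50 (2006), 561--581.

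\bibitem{BK} S.E. Boutiah and D. Kinzebulatov, {\it Strong solutions of SDEs with critical discontinuities in diffusion coefficients}. arXiv:2608.28528.

\bibitem{CJ} N. Champagnat and P.-E. Jabin, {\it Strong solutions to stochastic differential equations with rough coefficients}. Ann. Probab. 46 (2018), 1498--1541.

\bibitem{CD} G. Crippa and C. De Lellis, {\it Estimates and regularity results for the DiPerna--Lions flow}. J. Reine Angew. Math. 616 (2008), 15--46.

\bibitem{DL} R.J. DiPerna and P.-L. Lions, {\it Ordinary differential equations, transport theory and Sobolev spaces}. Invent. Math. 98 (1989), 511--547.

\bibitem{FLT} S. Fang, D. Luo and A. Thalmaier, {\it Stochastic differential equations with coefficients in Sobolev spaces}. J. Funct. Anal. 259 (2010), 1129--1168.

\bibitem{Fig} A. Figalli, {\it Existence and uniqueness of martingale solutions for SDEs with rough or degenerate coefficients}. J. Funct. Anal. 254 (2008), 109--153.

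\bibitem{Fol} H. F\"ollmer, {\it Time reversal on Wiener space}. Lecture Notes in Math. 1158, Springer, 1986, 119--129.

\bibitem{GP} L. Gr\"afner and N. Perkowski, {\it Weak well-posedness of energy solutions to singular SDEs with supercritical distributional drift}. arXiv:2407.09046.

\bibitem{GM} I. Gy\"ongy and T. Mart\'inez, {\it On stochastic differential equations with locally unbounded drift}. Czechoslovak Math. J. 51 (2001), 763--783.

\bibitem{Haj} P. Haj{\l}asz, {\it Sobolev spaces on an arbitrary metric space}. Potential Anal. 5 (1996), 403--415.

\bibitem{HR} E. Hess-Childs and K. Rowan, {\it Sharp pathwise nonuniqueness for additive SDEs}. arXiv:2604.23883.

\bibitem{IW} N. Ikeda and S. Watanabe, {\it Stochastic Differential Equations and Diffusion Processes}, second edition. North-Holland, 1989.

\bibitem{KM} D. Kinzebulatov and K.R. Madou, {\it Strong solutions of SDEs with singular (form-bounded) drift via R\"ockner--Zhao approach}. Stoch. Dyn. 24 (2024), 2450050.

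\bibitem{Kry} N.V. Krylov, {\it On strong solutions of It\^o's equations with $D\sigma$ and $b$ in Morrey classes containing $L_d$}. Ann. Probab. 51 (2023), 1729--1751.

\bibitem{KR} N.V. Krylov and M. R\"ockner, {\it Strong solutions of stochastic equations with singular time dependent drift}. Probab. Theory Related Fields 131 (2005), 154--196.

\bibitem{Leo} C. L\'eonard, {\it Girsanov theory under a finite entropy condition}. S\'eminaire de Probabilit\'es XLIV, Lecture Notes in Math. 2046, Springer, 2012, 429--465.

\bibitem{LR} H. L\"u and M. R\"ockner, {\it Sharp non-uniqueness in law for stochastic differential equations on the whole space}. arXiv:2510.08248.

\bibitem{Luo} D. Luo, {\it Absolute continuity under flows generated by SDE with measurable drift coefficient}. arXiv:1009.5525.

\bibitem{Luo15} D. Luo, {\it Quasi-invariance of the stochastic flow associated to It\^o's SDE with singular time-dependent drift}. arXiv:1401.1884.

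\bibitem{LZ} D. Luo and G. Zhao, {\it Strong solvability and its failure for critical SDEs}. arXiv:2610.41128.

\bibitem{RZ} M. R\"ockner and G. Zhao, {\it SDEs with critical time dependent drifts: strong solutions}. Probab. Theory Related Fields (2025).

\bibitem{Tre} D. Trevisan, {\it Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients}. Electron. J. Probab. 21 (2016), no. 22.

\bibitem{Ts75} B.S. Tsirelson, {\it An example of a stochastic differential equation having no strong solution}. Theory Probab. Appl. 20 (1975), 416--418.

\bibitem{Ts97} B.S. Tsirelson, {\it Triple points: from non-Brownian filtrations to harmonic measures}. Geom. Funct. Anal. 7 (1997), 1096--1142.

\bibitem{Ust} A.S. \"Ust\"unel, {\it Entropy, invertibility and variational calculus of the adapted shifts on Wiener space}. arXiv:0903.3891.

\bibitem{Ver} A.Yu. Veretennikov, {\it On the strong solutions of stochastic differential equations}. Theory Probab. Appl. 24 (1979), 354--366.

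\end{thebibliography}
\end{document}
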